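# Oscillatory integrals in polynomial time, and frequency-independent scattering in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a composite Filon–Clenshaw–Curtis rule for oscillatory integrals in any fixed dimension. The domain and phase may be arbitrary semialgebraic objects, and the amplitude may have algebraic and logarithmic singularities. Nothing is assumed about stationary points. The total cost of accuracy ε at frequency k is polynomial in log k, log(1/ε), the degrees and the coefficient lengths. For phases of finite smoothness, we determine the optimal cost up to logarithms. We also prove that sound-soft scattering by a smooth strictly convex body in ℝ³ can be solved to relative accuracy ε in $O(\varepsilon^{-\delta})$ operations, for every δ > 0, uniformly in the frequency. The main tool is a uniform analyticity theorem for partial integrals, proved with holomorphic motions.

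## 1. Introduction

We study

$$I(k)=\int_S f(x)\,w(x)\,e^{ikg(x)}\,dx,\qquad S\subset[0,1]^d,$$

where f is smooth and w carries the singularities. Interpolating f is easy. The difficulty is that the resulting moments are themselves integrals of this form.

### 1.1 Previous results

**One dimension.** Domínguez, Graham and Kim [DGK] substitute t = g(x) and apply the Filon–Clenshaw–Curtis (FCC) rule of [DGS2] on a graded mesh. They obtain any fixed algebraic order of convergence, uniformly in k. Their rule needs the positions and orders of the stationary points, and their constants are not uniform when such points coalesce.

Huybrechs, Kuijlaars and Lejon [HKL] treat two coalescing saddles. Gibbs, Hewett and Huybrechs [GHH] give a steepest descent algorithm for all polynomial phases. An analysis of that approach for model functions is announced in [W].

**Several dimensions.** There are Filon, Levin and steepest descent rules of high asymptotic order when stationary and resonance points are absent or of known type [IN, O, HV]. Chen, Serkh, Bremer and Aubry [CSBA] prove error estimates for a Levin method on rectangles that allow such points. Crew and Feldbrugge [CF] compute superasymptotic approximations for tame polynomial Morse phases; these lose accuracy near caustics. For d ≥ 2, I know of no earlier bound on total cost that is subpolynomial in k and uniform over all phases of a given degree ≥ 3.

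**Volumes.** The case k = 0 is already nontrivial. Lairez, Mezzarobba and Safey El Din [LMS] compute the volume of a *fixed* semialgebraic set in time quasi-linear in the number of digits. They do not bound the dependence of the total cost on the degrees and coefficients.

**Scattering.** The motivation of [DGK] is to solve scattering problems at frequency-independent cost; see the survey [CGLS]. For smooth convex obstacles in the plane, about $k^{1/9}$ degrees of freedom suffice [DGS1]. This was improved to $k^\delta$ [EO, EE], and to a bounded number if enough terms of the asymptotic expansion are supplied [E]. These theorems count unknowns rather than operations. In three dimensions there are effective algorithms [BG, GH], but I know of no proof of frequency-independent cost.

### 1.2 Results

Fix d. In Sections 1–5, C denotes a constant depending only on d, unless stated otherwise. Always 0 < ε < 1/2.

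Let D ≥ 2 be an integer and W ≥ 1. We say that (S, g, w) has **size (D, W)** if the following hold.

1. The phase g maps S to [−1,1], and $E=\{(t,x)\in\mathbb R\times S: g(x)<t\}$ is defined by a Boolean combination of sign conditions on real polynomials $q_i$.
2. The weight is $w=\prod_i|p_i|^{\beta_i}(\log|p_i|)^{m_i}$. Here $\beta_i\in\mathbb R$, the $m_i\ge0$ are integers, and the $p_i$ are real polynomials with $1/W\le\max_{[0,1]^d}|p_i|\le W$.
3. The number of $p_i$, the sum of the degrees of all $q_i$ and $p_i$, and $\sum(|\beta_i|+m_i)$ are each at most D. Also $\|w\|_{L^{1+1/D}(S)}\le W$.

This includes polynomial phases, distance phases such as |x−y|, and weakly singular kernels. Stationary points may be degenerate or non-isolated. They may lie arbitrarily close to each other, to the boundary, or to the singularities of w.

Let $\|f\|_D$ be the supremum of |f| over the points of $\mathbb C^d$ at $\ell^\infty$-distance less than 1/D from $[0,1]^d$. Writing this norm presumes that f is holomorphic there.

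**Theorem 1 (the rule).** *Let (S, g, w) have size (D, W), and let K ≥ 1. The rule Q of Section 4 uses at most*

$$D^C\log^{2d+2}(KW/\varepsilon)$$

*values of f, at points of S independent of k, and satisfies*

$$|I(k)-Q(k)|\le\varepsilon\|f\|_D\qquad(|k|\le K).$$

*If g is a polynomial of degree at most D, then $D^C\log^{2d+2}(W/\varepsilon)$ values give this bound for all real k at once. The only oscillatory moments used are those of the one-dimensional FCC rule.*

Replacing ε by $\varepsilon K^{-r}$ gives error $\varepsilon|k|^{-r}\|f\|_D$ for any prescribed r. The first bound on the number of values then changes only by a factor depending on r and d.

An *oracle* for a function returns its value at a rational point to a requested precision. We charge for writing the query and the answer.

**Theorem 2 (polynomial time).** *There is a deterministic algorithm with the following property. Given rational data of size (D, W), rational k and ε, and an oracle for f with $\|f\|_D\le1$, it computes I(k) to within ε. The number of bit operations is polynomial in D and in the binary length of the input, including k, W and ε.*

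*In particular, the volume of a semialgebraic subset of $[0,1]^d$ can be computed to n bits in time polynomial in n, the degrees and the length of its description.*

**Theorem 3 (general phases).** *Let f and a real phase g be given by oracles. Let k ≥ 1, and suppose k and ε have $O(\log(k/\varepsilon))$ bits.*

*(a) Theorem 2 remains true for every analytic phase with $\|g\|_D\le1$, provided (S, 0, w) has size (D, W).*

*(b) Let $S=[0,1]^d$, $w=1$, $\|f\|_{C^r}\le1$ and $\|g\|_{C^s}\le1$, with integers r, s ≥ 1. Put*

$$n_*=\varepsilon^{-d/r}+(k/\varepsilon)^{d/s}.$$

*Then I(k) can be computed to within ε in $Cn_*\log^C(k/\varepsilon)$ bit operations. For $\varepsilon\le\varepsilon_0$, every deterministic algorithm needs at least $cn_*$ function values in the worst case. Here $c,C,\varepsilon_0>0$ depend only on d, r, s.*

For the last theorem, let Γ be the $C^\infty$ boundary of a convex body in ℝ³, with positive Gaussian curvature and outward normal n. It is given by an oracle for the map sending ω ≠ 0 to the point with normal ω/|ω|. Choose coordinates in which the incident direction is a = (0,0,1).

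Let $u_k$ solve $(\Delta+k^2)u_k=0$ outside Γ, with $u_k=0$ on Γ and $u_k-e^{ika\cdot x}$ outgoing. By Green's formula, $u_k$ is determined by the amplitude $V_k$ in

$$\partial_nu_k=k\,e^{ika\cdot x}\,V_k\quad\text{on }\Gamma.$$

**Theorem 4 (scattering).** *For every δ > 0 there is an algorithm that, given k ≥ 1 and ε, outputs a function $\widetilde V$ with $\|V_k-\widetilde V\|_{L^2(\Gamma)}\le\varepsilon$. Apart from reading k, it uses at most $C(\Gamma,\delta)\,\varepsilon^{-\delta}$ bit operations.*

Since $V_k$ has a nonzero limit as k → ∞, ε is a relative error. The count includes all quadrature and linear algebra. In particular, accuracy $k^{-r}$ costs $O(k^\delta)$ for all r, δ > 0.

### 1.3 The method

As in [DGK], the outermost variable is the value t of the phase. We integrate out the other variables one at a time and locate the singularities with discriminants. This is Collins' elimination scheme [C]. Related recursions are used for quadrature by Saye [S] and for volumes in [LMS].

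The new step is Proposition 7. It bounds the complex continuation of every partial integral, however closely the singularities cluster. The use of hyperbolic geometry to obtain such uniformity is inspired by the complex cells of Binyamini and Novikov [BN]. The Hölder estimate in the proof goes back to the λ-lemma of Mañé, Sad and Sullivan [MSS].

## 2. Tools

We use three classical facts.

**(P) Polynomial inequalities.** Let p have degree at most D and $\max_{[0,1]^d}|p|=1$. The absolute values of its coefficients sum to at most $C^D$, by the Bernstein–Walsh and Cauchy inequalities. By the Remez inequality of Brudnyi and Ganzburg [BrG],

$$\operatorname{vol}\{x\in[0,1]^d:|p(x)|\le\eta\}\le4d\,\eta^{1/D}.$$

**(S) Schottky's theorem.** There is an absolute constant B ≥ 1 with the following property. If φ is holomorphic on |z| < R, omits 0 and 1, and has |φ(0)| ≤ 1, then |φ| ≤ B on |z| ≤ R/2.

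**(H) Harnack's inequality.** If φ is holomorphic and zero-free on |z| < R, with |φ| ≤ A, then

$$|\varphi(z)|\le(A|\varphi(0)|)^{1/2}\qquad(|z|\le R/3).$$

This is Harnack's inequality for the nonnegative harmonic function log(A/|φ|).

A *holomorphic motion* of Y ⊂ ℂ over a disc centred at 0 is a map h(z,y) that is holomorphic in z, injective in y ∈ Y, and satisfies h(0,y) = y.

**Lemma 5.** *Let Y ⊂ ℂ be finite, invariant under conjugation, and contain 0 and 1. Let h be a holomorphic motion of Y in ℂ over |z| < 1 that fixes 0 and 1 and satisfies $h(\bar z,\bar y)=\overline{h(z,y)}$. Over |z| < 1/3, h extends to a holomorphic motion of ℂ such that, for real z, h(z,·) restricts to an increasing homeomorphism of [0,1].*

*Proof.* If Y = {0,1}, take the identity. Otherwise add ∞ as a fixed point. Bers and Royden [BR, Theorem 3] prove that over |z| < 1/3 there is exactly one extension to the sphere whose Beltrami coefficient on ℂ∖Y has the form $\lambda(y)^{-2}\overline{\psi(z,y)}$. Here λ is the hyperbolic density of ℂ∖Y, and ψ is holomorphic in y and antiholomorphic in z. Each h(z,·) is a quasiconformal homeomorphism.

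The map $\overline{h(\bar z,\bar y)}$ is another extension of the same form, so it equals h. For real z, therefore, h(z,·) maps ℝ continuously and injectively to ℝ and fixes 0 and 1. ∎

### Graded meshes

Let Y ⊂ ℂ be a nonempty set of at most ν points, and let κ ≥ 2. Call an interval J *good* if its midpoint has distance at least κ|J| from Y.

Start with [0,1]. Keep each good interval and bisect each bad one, except that bad intervals of length $2^{-N}$ are discarded. The closed intervals kept form the mesh $\mathcal M(Y,\kappa,N)$.

There are at most $(2\kappa+1)\nu\le3\kappa\nu$ bad dyadic intervals of any one length. Hence

$$\text{at most }6\kappa\nu\text{ intervals of each length are kept, and at most }3\kappa\nu\text{ are discarded.}\tag{1}$$

For N = ∞ nothing is discarded, and the mesh tiles [0,1]∖Y.

## 3. Integration preserves uniform analyticity

We use variables $x_0=t,x_1,\dots,x_d$. Let P be a nonzero real polynomial in these variables, of degree at most 3D. Write sqf for the square-free part, and define

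$$P_d=\operatorname{sqf}\big(x_d(x_d-1)P\big),\qquad P_{j-1}=\operatorname{sqf}\Big(x_{j-1}(x_{j-1}-1)\operatorname{Res}_{x_j}(P_j,\partial_{x_j}P_j)\Big).$$

Thus $P_j$ depends only on $x_0,\dots,x_j$. Put

$$U_j=\{x\in\mathbb C^{j+1}:P_0P_1\cdots P_j\ne0\},\qquad R_j=U_j\cap[0,1]^{j+1}.$$

**Lemma 6.** *Each $P_j$ is nonzero and has degree at most $\nu:=(3D+2)^{2^d}$. For j ≥ 1 and $x\in U_{j-1}$, the polynomial $P_j(x,\cdot)$ has degree independent of x. Its roots are simple and include 0 and 1.*

*Proof.* By Gauss's lemma, $P_j$ is square-free over $\mathbb R(x_0,\dots,x_{j-1})$, so its resultant with $\partial_{x_j}P_j$ is not the zero polynomial. Up to sign, this resultant is the leading coefficient times the discriminant. It does not vanish on $U_{j-1}$. Finally, if $\deg P_j=n\ge2$, then $\deg P_{j-1}\le n(n-1)+2\le n^2$. ∎

A **real disc** in $U_j$ is a holomorphic map $\gamma:\{|z|<1\}\to U_j$ with $\gamma((-1,1))\subset R_j$.

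Let 0 < ρ ≤ 1. A Borel function $F:R_j\to\mathbb C$ is **(ρ, M)-tame** if, for every real disc γ in $U_j$, the function F∘γ on (−ρ,ρ) has a holomorphic extension to |z| < ρ bounded by M. Constant discs show that then |F| ≤ M.

**Proposition 7.** *There is an absolute constant $C_0\ge1$ such that, if j ≥ 1 and F is (ρ, M)-tame on $R_j$, then*

$$G(x)=\int_0^1F(x,y)\,dy$$

*is $(\rho/18,\ C_0\nu M)$-tame on $R_{j-1}$.*

*Proof.* G is Borel by Fubini's theorem. Fix a real disc γ in $U_{j-1}$.

By Lemma 6, the roots of $P_j(\gamma(z),\cdot)$ are holomorphic functions on the unit disc that never collide. They form a holomorphic motion of the set Y of roots at z = 0. This motion fixes 0 and 1. It has the symmetry required in Lemma 5, because $P_j$ is real and $\gamma(\bar z)=\overline{\gamma(z)}$. Let h be the extension given by that lemma.

*Step 1: a Hölder bound.* For a ∈ (0,1), the function h(·,a) omits 0 and 1 on |z| < 1/3. By (S), |h(z,a)| ≤ B for |z| ≤ 1/6. This also holds for a = 0 and a = 1.

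For distinct a, b ∈ [0,1], the difference h(z,b) − h(z,a) is therefore zero-free and bounded by 2B on |z| < 1/6. By (H),

$$|h(z,b)-h(z,a)|\le(2B|b-a|)^{1/2}\qquad(|z|\le1/18).\tag{2}$$

*Step 2: short chords avoid the roots.* Let J = [a,b] belong to $\mathcal M=\mathcal M(Y,4B+1,\infty)$, and let e ∈ Y. Then |e−a| ≥ 4B|J|. By injectivity of h, the function

$$\varphi(z)=\frac{h(z,b)-h(z,a)}{h(z,e)-h(z,a)}$$

is holomorphic on |z| < 1/3 and omits 0 and 1. Also |φ(0)| ≤ 1/(4B). By (S) and then (H), |φ(z)| ≤ 1/2 for |z| ≤ 1/18.

So the segment from h(z,a) to h(z,b) contains no root of $P_j(\gamma(z),\cdot)$. For s ∈ [0,1], put

$$\gamma_{J,s}(z)=\big(\gamma(z),\ (1-s)h(z,a)+s\,h(z,b)\big).$$

We have shown that $z\mapsto\gamma_{J,s}(z/18)$ is a real disc in $U_j$. Hence $F\circ\gamma_{J,s}$ has a holomorphic extension $F_{J,s}$ to |z| < ρ/18, bounded by M.

Its Taylor coefficients are limits of real difference quotients, so they are Borel in s. Thus $\int_0^1F_{J,s}\,ds$ is holomorphic and bounded by M on the same disc.

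*Step 3: summation.* For real z, the intervals h(z,J), J ∈ $\mathcal M$, tile [0,1] up to a finite set. For real |z| < ρ/18 this gives

$$G(\gamma(z))=\sum_{J=[a,b]\in\mathcal M}\big(h(z,b)-h(z,a)\big)\int_0^1F_{J,s}(z)\,ds.$$

By (1) and (2), on the complex disc |z| < ρ/18 the series is dominated by

$$M(2B)^{1/2}\sum_{J\in\mathcal M}|J|^{1/2}\le M(2B)^{1/2}\,6(4B+1)\nu\sum_{l\ge0}2^{-l/2}=:C_0\nu M.$$

Its sum is the required holomorphic extension. ∎

## 4. The rule, and the proof of Theorem 1

By linearity we may assume $\|f\|_D\le1$.

### 4.1 Preparation

Replace g by 1/2 + g/4. This multiplies k by 4 and I(k) by a known unimodular factor. Now 1/4 ≤ g ≤ 3/4.

For the statement about polynomial phases we use a different affine normalisation. We make the constant term 1/2 and make the absolute values of the other coefficients sum to 1/4. Again 1/4 ≤ g ≤ 3/4. (A constant phase reduces to the case k = 0.) By (P), $\max_{[0,1]^d}|g-t|\ge C^{-D}$ for every real t, and hence

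$$\operatorname{vol}\{x\in[0,1]^d:|g(x)-t|\le2^{-N}\}\le C\,2^{-N/D}.\tag{3}$$

Next let $S_\eta=\{x\in S:|p_i(x)|>\eta\text{ for all }i\}$. Hölder's inequality and (P) give

$$\int_{S\setminus S_\eta}|fw|\le W\big(4dD(W\eta)^{1/D}\big)^{1/(D+1)}.\tag{4}$$

Choose η to be the largest power of 2 for which the right side is at most ε/2. Then $\log(1/\eta)\le CD^2\log(W/\varepsilon)$.

Define

$$F(t,x)=\begin{cases}f(x)w(x),&x\in S_\eta\text{ and }g(x)<t,\\0,&\text{otherwise.}\end{cases}$$

Let P be the product of the nonconstant polynomials among $q_i$, $p_i$ and $p_i\pm\eta$. Its degree is at most 3D. Form $P_j$, $U_j$ and $R_j$ as in Section 3.

**Lemma 8.** *F is (ρ, M)-tame on $R_d$, with $\rho=1/(4BD)$ and $0\le\log M\le D^C\log(W/\varepsilon)$. Moreover |fw| ≤ M on $S_\eta$.*

*Proof.* Let γ be a real disc in $U_d$. Every factor of P has constant sign on γ((−1,1)). So on (−1,1), either F∘γ = 0, or F∘γ = (fw)∘γ with all $|p_i\circ\gamma|>\eta$. Consider the second case.

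Each coordinate $\gamma_l$ omits 0 and 1, so $|\gamma_l|\le B$ on |z| ≤ 1/2 by (S). Schwarz's lemma gives $|\gamma_l(z)-\gamma_l(0)|\le4B|z|$ there. Hence f∘γ is holomorphic and bounded by 1 on |z| < ρ.

Since $p_i\circ\gamma$ has no zeros, $\log|p_i\circ\gamma|$ extends from (−1,1) to a holomorphic function $L_i$ on the unit disc. By (P), $\operatorname{Re}L_i\le CD+\log W$ on |z| ≤ 1/2. Also $|L_i(0)|\le\log(W/\eta)$. The Borel–Carathéodory inequality gives

$$|L_i(z)|\le C\big(D+\log(W/\eta)\big)\qquad(|z|\le1/6).$$

Thus $\prod_ie^{\beta_iL_i}L_i^{m_i}$ extends w∘γ and is bounded on |z| < ρ by

$$M=\exp\big(CD(D+\log(W/\eta))\big).$$

The bound on $S_\eta$ follows directly from $\eta<|p_i|\le W$. ∎

Put $F_d=F$ and $F_{j-1}(x)=\int_0^1F_j(x,y)\,dy$. By Proposition 7, every $F_j$ is $(\rho_*,M_*)$-tame, where

$$\rho_*=18^{-d}\rho,\qquad M_*=(C_0\nu)^dM,\qquad\log M_*\le D^C\log(W/\varepsilon).\tag{5}$$

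Let μ be the image under g of the complex measure fw dx on $S_\eta$. It is supported in [1/4, 3/4] and has total variation at most M. By Fubini's theorem and (4),

$$F_0(t)=\mu((-\infty,t))\quad(t\in R_0),\qquad\Big|I(k)-\int e^{ikt}\,d\mu(t)\Big|\le\varepsilon/2.\tag{6}$$

### 4.2 Definition of the rule

Set $\kappa=1+\lceil1/\rho_*\rceil$. Let N ≥ 2 be an integer, to be fixed below, with $3\kappa\nu2^{-N}<1/4$.

**Nodes.** Take the N+1 Clenshaw–Curtis points of [0,1]. Their Lebesgue constant is at most $1+\frac2\pi\log(N+1)\le N$. Round the interior points to dyadic rationals of O(log N) bits, with error at most $1/(4N^3)$. By Markov's inequality $\|p'\|_\infty\le2N^2\|p\|_\infty$, the rounded points have Lebesgue constant at most 2N.

On an interval J, denote the rescaled points by $y_{J,i}$ and their Lagrange polynomials by $\ell_{J,i}$. Both endpoints of J are nodes.

**Meshes.** For $x\in R_{j-1}$, approximate all complex roots of $P_j(x,\cdot)$ to within $2^{-N}$. Call the resulting set Y, and put $\mathcal M_j(x)=\mathcal M(Y,\kappa,N)$. Define $\mathcal M_0$ in the same way from $P_0$.

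The midpoint of each kept interval J has distance at least $(\kappa-1)|J|\ge|J|/\rho_*$ from the true roots. In particular $\{x\}\times J\subset R_j$.

**Inner integrals.** Put $\widetilde F_d=F$, and for j = d, …, 1 define

$$\widetilde F_{j-1}(x)=\sum_{J\in\mathcal M_j(x)}\sum_{i=0}^N\widetilde F_j(x,y_{J,i})\int_J\ell_{J,i}(y)\,dy.$$

**The Filon step.** A *gap* is a nonempty open interval (α,α′) between consecutive intervals of $\mathcal M_0$. The rule is

$$Q(k)=\sum_{J\in\mathcal M_0}\sum_{i=0}^N\widetilde F_0(y_{J,i})\int_J\ell_{J,i}'(t)\,e^{ikt}\,dt+\sum_{\text{gaps }(\alpha,\alpha')}e^{ik\alpha}\big(\widetilde F_0(\alpha')-\widetilde F_0(\alpha)\big).\tag{7}$$

The frequency enters only in this last step. The integrals in (7) are linear combinations of the FCC moments of [DGS2]. By (1), the number of values of f used is at most

$$\big(6\kappa\nu(N+1)^2\big)^{d+1}\le D^CN^{2d+2}.\tag{8}$$

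### 4.3 Error estimate

**Local approximation.** Let $J\in\mathcal M_j(x)$ have midpoint c; for j = 0, omit x. The map $z\mapsto(x,\ c+z|J|/\rho_*)$ is a real disc. By tameness, $F_j(x,\cdot)$ extends holomorphically to |y−c| < |J| with bound $M_*$.

Let $T_J$ be its Taylor polynomial of degree N at c. Cauchy's estimates give

$$\sup_J|F_j(x,\cdot)-T_J|\le M_*2^{-N},\qquad\int_J\big|(F_j(x,\cdot)-T_J)'\big|\le2M_*2^{-N}.\tag{9}$$

**Inner integrals.** Let $e_j=\sup_{R_j}|F_j-\widetilde F_j|$, so that $e_d=0$. The discarded intervals, the interpolation error and the errors in the nodal values contribute, respectively, the three terms in

$$e_{j-1}\le3\kappa\nu M_*2^{-N}+(1+2N)M_*2^{-N}+2Ne_j.$$

Hence $e_0\le D^CN^dM_*2^{-N}$.

**Kept intervals of $\mathcal M_0$.** The function $F_0$ is analytic near each $J\in\mathcal M_0$. By (6), $d\mu=F_0'\,dt$ there.

Let $H_J$ interpolate the values $\widetilde F_0(y_{J,i})$. Then $\sup_J|T_J-H_J|\le2N(M_*2^{-N}+e_0)$. The total variation of a complex polynomial of degree at most N is at most 4N times its supremum. Together with (9), this gives

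$$\Big|\int_Je^{ikt}\,d\mu-\int_Je^{ikt}H_J'\,dt\Big|\le\int_J|F_0'-H_J'|\le10N^2(M_*2^{-N}+e_0).$$

**Gaps.** The discarded intervals have total length less than 1/4. So μ has no mass before the first kept interval or after the last.

On a gap, $\mu((\alpha,\alpha'))=F_0(\alpha')-F_0(\alpha)$. The error of the corresponding term of (7) is therefore at most

$$2e_0+\int_{(\alpha,\alpha')}|e^{ikt}-e^{ik\alpha}|\,d|\mu|(t).$$

These integrals sum to at most $3\kappa\nu M|k|2^{-N}$. If g is a polynomial, we may instead bound the integrand by 2 and apply (3) to each discarded interval. This bounds the sum by $C\kappa\nu M2^{-N/D}$, for every k.

**Conclusion.** There are at most $6\kappa\nu(N+1)$ kept intervals, and fewer gaps. Adding the contributions,

$$\Big|\int e^{ikt}d\mu-Q(k)\Big|\le D^CN^CM_*\cdot\begin{cases}(1+|k|)\,2^{-N}&\text{in general},\\2^{-N/D}&\text{for polynomial }g.\end{cases}$$

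By (5), this is at most ε/2 for $N=\lceil D^{C'}\log(KW/\varepsilon)\rceil$, with C′ = C′(d) large enough. For polynomial g we can omit K. Now (6) and (8) prove Theorem 1. ∎

## 5. Computational cost

### Proof of Theorem 2

Take K = 1 + |k|. Here "polynomial" means polynomial in D and the input length. The numbers N, κ, ν and log(1/η) are polynomially bounded. We check each operation in Section 4.

1. Constructing $P_d,\dots,P_0$ takes a fixed number of resultants and square-free parts, in a fixed number of variables. These are computable in polynomial time [C, BPR].
2. Every node is a dyadic rational with O(N) bits. So each $P_j(x,\cdot)$ that occurs is a square-free rational polynomial of polynomial size. Its complex roots can be approximated to within $2^{-N}$ in polynomial time [Pa]. The mesh is then found by rational comparisons.
3. The Lagrange polynomials, the inner weights and the sign tests defining F are computed exactly in rational arithmetic.
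4. At nodes in $S_\eta$ we have $\eta<|p_i|\le W$. So w can be evaluated to polynomially many bits in polynomial time. The values of f come from the oracle.
5. For |k| ≤ 1, the moments in (7) are computed from the Taylor series of the exponential. For |k| > 1, repeated integration by parts gives a finite formula involving rational numbers and the values of $e^{ikt}$ at the endpoints. Either way, polynomially many bits take polynomial time.

Finally, Q(k) is a sum of polynomially many products. Each product has a bounded number of factors, and each factor has modulus at most $2^{\text{polynomial}}$. So polynomially many working bits give Q(k) to within ε. Applying this with ε/2 proves the first assertion.

For volumes, take f = w = 1, g = 0 and k = 0. ∎

### Proof of Theorem 3

**(a)** Use tensor Chebyshev interpolation of degree $D^C\log(kW/\varepsilon)$, and round the coefficients. This gives, in polynomial time, a rational polynomial $\tilde g$ with $|g-\tilde g|\le\varepsilon/(2kW)$ on the cube. Since $\|w\|_{L^1(S)}\le W$, replacing g by $\tilde g$ changes I(k) by at most ε/2. Apply Theorem 2 with phase $\tilde g/2$, frequency 2k and tolerance ε/2.

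**(b) Upper bound.** Divide the cube into $m^d$ equal subcubes, with $m=\lceil Cn_*^{1/d}\rceil$. On each subcube, interpolate f and g by rational polynomials of fixed degree. The errors are $O(m^{-r})$ and $O(m^{-s})$, and the coefficients need $O(\log(k/\varepsilon))$ bits.

This changes the integral by $O(m^{-r}+km^{-s})$, which is at most ε/2 for large C. Rescale each subcube to the unit cube and apply Theorem 2 with tolerance ε/2. That theorem is uniform in the phase, so each subcube costs $C\log^C(k/\varepsilon)$.

**Lower bound.** We use the standard bump function argument. Suppose an algorithm uses n values on the input (f,g) = (1/2, 0). Put $m=\lceil(2n+1)^{1/d}\rceil$. At least half of the $m^d$ open subcubes contain no sample point.

Let φ be the sum of rescaled copies of a fixed smooth bump on those subcubes, so that 0 ≤ φ ≤ 1 and ∫φ ≥ c. The inputs

$$(1/2+cm^{-r}\varphi,\ 0)\qquad\text{and}\qquad(1/2,\ \theta\varphi),\quad\theta=\min(cm^{-s},1/k),$$

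are admissible for small c and produce the same samples as (1/2, 0).

The first changes I(k) by at least $c'm^{-r}$. The second changes its imaginary part by $\frac12\int\sin(k\theta\varphi)\ge c'k\theta$. Both changes must be at most 2ε. For small ε this forces $m^{-r}\le C\varepsilon$ and $km^{-s}\le C\varepsilon$. Hence $n\ge cn_*$. ∎

## 6. Scattering: proof of Theorem 4

In this section constants may depend on Γ and δ, but never on k or ε. It suffices to achieve error Cε when ε is a small power of 2.

### 6.1 Two known results

**Stability.** The function $v=e^{ika\cdot x}V_k$ solves the combined field equation

$$Av=b,\qquad A=\tfrac12I+T,\qquad b=i(n\cdot a-1)\,e^{ika\cdot x}.$$

The operator T has kernel $\mathcal K(x,y,|x-y|)$, where

$$\mathcal K(x,y,r)=\frac{e^{ikr}}{4\pi}\Big(\frac{(ikr-1)\,n(x)\cdot(x-y)}{r^3}-\frac{ik}{r}\Big).$$

Chandler-Wilde and Monk [CM, Theorem 4.3] prove that $\|A^{-1}\|_{L^2\to L^2}\le C$ for k ≥ 1. Their result holds for smooth obstacles that are star-shaped with respect to a ball.

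Since $|n(x)\cdot(x-y)|\le C|x-y|^2$ on Γ, we have

$$|\mathcal K|\le Ck/r,\qquad|\partial_r\mathcal K|\le Ck^2/r^2\qquad(|x-y|\le r\le1+\operatorname{diam}\Gamma).\tag{10}$$

Schur's test then gives ‖A‖ ≤ Ck.

**Regularity.** Melrose and Taylor [MT, §9] prove the following; see also [ABER]. Near the shadow boundary Σ = {n·a = 0},

$$V_k(x)\sim\sum_{l,j\ge0}k^{-1/3-2l/3-j}\,b_{lj}(x)\,\Psi^{(l)}\big(k^{1/3}Z(x)\big).\tag{11}$$

The functions $b_{lj}$, Z and Ψ are smooth, and Z is real and vanishes exactly to first order on Σ. As τ → +∞, $\Psi(\tau)\sim\sum_{j\ge0}c_j\tau^{1-3j}$, with termwise differentiation. As τ → −∞, Ψ and its derivatives decrease rapidly.

For each s, a sufficiently long partial sum of (11) has error $O(k^{-s})$ in $C^s$. Away from Σ, $V_k$ has an expansion in powers of 1/k with smooth coefficients, in the same sense. Its leading term is the Kirchhoff amplitude $V_\infty=2i\min(n\cdot a,0)$.

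Since $\Psi(\tau)=c_0\max(\tau,0)+O(1)$, it follows that $\|V_k-V_\infty\|_\infty\le Ck^{-1/3}$. If $k>\varepsilon^{-3}$, the algorithm outputs $V_\infty$. From now on we assume

$$1\le k\le\varepsilon^{-3}.$$

In this range the algorithm uses none of the functions in (11).

### 6.2 The approximation space

The coordinate planes cut the surface of $[-1,1]^3$ into 24 unit squares. Radial projection to the sphere, followed by the inverse Gauss map, gives smooth charts $\chi:[0,1]^2\to\Gamma$ that tile Γ. In each chart meeting Σ, choose the coordinates $(u_1,u_2)$ so that Σ is the edge $u_1=0$.

The vector fields $u_1\partial_{u_1}$ and $\partial_{u_2}$ send Z to smooth multiples of Z. On a function of $\tau=k^{1/3}Z$, they therefore act as smooth multiples of $\tau\partial_\tau$. Moreover,

$$|(\tau\partial_\tau)^s\Psi^{(l)}(\tau)|\le C_{s,l}(1+|\tau|)\le C'_{s,l}\,k^{1/3}.$$

Every term of (11) carries a factor at most $k^{-1/3}$. So each iterated derivative of $V_k\circ\chi$ along these two fields is bounded uniformly in k.

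In every chart take the rectangles

$$[2^{-j-1},2^{-j}]\times[0,1],\qquad0\le j<10\log_2(1/\varepsilon).$$

After rescaling such a rectangle to the unit square, each $C^s$ norm of $V_k$ is bounded independently of j and k.

Fix θ ∈ (0,1/3], to be chosen in terms of δ, and put $m=\lceil\varepsilon^{-\theta}\rceil$. Let X consist of the functions $e^{ika\cdot x}q$, where q is a polynomial of degree at most m in each variable on each rectangle, and q = 0 on the remaining strips. Then

$$\dim X\le Cm^2\log(1/\varepsilon)\le C/\varepsilon.$$

The strips have area $O(\varepsilon^{10})$. On the rectangles, Jackson's theorem gives uniform error $C_sm^{-s}$ for every s. Hence

$$\operatorname{dist}_{L^2}(v,X)\le C\varepsilon^5.$$

### 6.3 The linear system

Let $v_X$ minimise $\|Av_X-b\|_{L^2}$ over X. Then

$$\|v-v_X\|\le\|A^{-1}\|\,\|A\|\operatorname{dist}(v,X)\le C\varepsilon^2.$$

As a basis $\phi_i$ of X, take $e^{ika\cdot x}$ times the tensor Legendre polynomials on the rectangles. Scale them by rational constants so that their $L^2(du)$ norms lie in [1,2]. The eigenvalues of their Gram matrix in $L^2(\Gamma)$ then lie between two positive constants.

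The normal equations have matrix entries $(A\phi_j,A\phi_i)$ and right side $(b,A\phi_i)$. The matrix is bounded below by a positive constant, because $\|A^{-1}\|\le C$. The solution vector is bounded, because $\|v_X\|\le C$.

Since dim X ≤ C/ε, errors $O(\varepsilon^3)$ in the entries change the solution by $O(\varepsilon^2)$. It remains to compute the entries to this accuracy.

### 6.4 Computing the entries

Put $\sigma=\varepsilon^{30}$ and replace r = |x−y| in the kernel by $(r^2+\sigma^2)^{1/2}$. By (10), the kernel changes by at most

$$Ck^2\min(1/r,\ \sigma/r^2)\le Ck^2\sigma^{1/2}r^{-3/2}.$$

By Schur's test, A changes by $O(\varepsilon^9)$ in norm. So the entries change by $O(\varepsilon^6)$.

Now expand $A=\frac12I+T$ and pass to the charts. Each entry becomes a sum of a bounded number of integrals, over boxes of dimension 2, 4 or 6, of the form

$$\int q\;p_1^{-l_1/2}\,p_2^{-l_2/2}\,\exp\Big(ik\big(\psi+\iota_1\sqrt{p_1}-\iota_2\sqrt{p_2}\big)\Big)\,du.\tag{12}$$

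The ingredients are as follows.

- The indices satisfy $l_j\in\{0,1,2,3\}$ and $\iota_j\in\{0,1\}$.
- For integration points $x,y_1,y_2\in\Gamma$, we have $p_j=|x-y_j|^2+\sigma^2$. If $y_j$ is absent, then $l_j=\iota_j=0$.
- The function ψ is linear in the integration points.
- The amplitude q is a polynomial in k, $1/\pi$, the chart variables, the charts, their first derivatives and the normal. This includes the surface element, which is $\pm\,n\cdot(\partial_1\chi\times\partial_2\chi)$.

Because $p_j\ge\sigma^2$, the integrand is Lipschitz in k, $1/\pi$ and the values of χ, ∂χ and n∘χ. The Lipschitz constant is at most $C\varepsilon^{-C_1}$, with $C_1$ absolute.

Replace the smooth functions χ and n∘χ by their tensor Chebyshev interpolants of degree m. The $C^1$ error is $O(m^{-s})$ for every s, and hence $O(\varepsilon^{C_1+3})$. Round the interpolants, k and $1/\pi$ to rational data with the same accuracy. This changes (12) by $O(\varepsilon^3)$. The bound $p_j\ge\sigma^2$ is preserved, since $p_j-\sigma^2$ is still a sum of squares.

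After rescaling the box to a unit cube, $q,\psi,p_1,p_2$ are polynomials of degree O(m). Their coefficients have length polynomial in m and log(1/ε). By the Tarski–Seidenberg theorem, the condition

$$\psi+\iota_1\sqrt{p_1}-\iota_2\sqrt{p_2}<t$$

is a fixed Boolean combination of polynomial sign conditions in $(t-\psi,p_1,p_2)$.

After dividing the phase by a constant, the data of (12) therefore have size (D, W) with D = O(m) and $W=O(\sigma^{-6})$. Also $\log(1+\|q\|_D)$ is polynomially bounded in m and log(1/ε). Theorem 2, with d ≤ 6, computes (12) to within $\varepsilon^3$ in time polynomial in m and log(1/ε).

The resulting rational linear system is solved exactly in polynomial time. Its solution gives a piecewise polynomial $\widetilde V$ with $\|V_k-\widetilde V\|_{L^2}\le C\varepsilon^2$.

The total cost is at most $C(m\log(1/\varepsilon))^{C_2}$, with $C_2$ absolute. Choosing $\theta\le\delta/(2C_2)$ proves Theorem 4. ∎

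## 7. Limitations

These are complexity theorems. The constants and exponents are large, and I do not claim that the rule as written is competitive in practice.

The exponent of D grows exponentially with d. A bound polynomial in d as well is not to be expected, since computing volumes of polytopes is #P-hard [DF]. I do not know whether the exponent in Theorem 2 can be made polynomial in d, or whether Theorem 4 holds with cost polynomial in log(1/ε) when Γ is analytic.
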